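\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}\newcommand{\bE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\Mgn}{\mathcal{M}_{g,n}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Adm}{\mathrm{Adm}}\newcommand{\Hur}{\mathrm{Hur}}
\newcommand{\MS}{\mathcal{MS}}\newcommand{\Rub}{\mathbb{P}\mathbf{Rub}}
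\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Strata of differentials and Hurwitz cycles as degeneracy loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove closed formulas for the classes of the closures of all strata of $k$-differentials, holomorphic or meromorphic, and of all Hurwitz loci of covers of the projective line, including the hyperelliptic locus in every genus. The formulas hold in the logarithmic Chow ring. Each multiplies the Chern class of a derived pushforward by a piecewise polynomial that counts connected components in level graphs.

For the proof we modify, along the boundary, the complex whose degeneracy locus is the double ramification locus. The modification imposes the global residue condition and removes all excess components. It also gives the exact normal bundle of the multi-scale space in the space of rubber curves, and a formula for volumes without completion terms.
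\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Strata of $k$-differentials of a given type $\mu=(m_1,\dots,m_n)$ and Hurwitz loci of covers of $\bP^1$ are two of the basic families of subvarieties of $\Mgn$. The classes of their closures in $\Mbar_{g,n}$ govern Masur--Veech volumes \cite{CMS} and Hurwitz numbers. They can be computed recursively, see \cite{FP18,Sau,HS,BHPSS} for strata and \cite{FP05,Ben,NSS} for Hurwitz loci.

A natural problem is to find closed formulas for these classes. For holomorphic abelian strata an expression through Witten's $r$-spin class was conjectured in \cite{PPZ}. For Hurwitz cycles, \cite{Ben} records that no closed formula is known in general, and the formula of \cite{NSS} for the hyperelliptic locus is recursive. Closed formulas do exist for a virtual substitute, the double ramification (DR)-cycle \cite{JPPZ,BHPSS,HMPPS,CH}.

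The DR-locus, however, has extra components over the boundary, often of excess dimension. M\"oller and Prado \cite{MP} study these components in the space of rubber curves. They compute the part of the excess contribution that the top power of the tautological class detects, and obtain a recursion between true and completed volumes. Here we remove the extra components before taking any Chern class, so that no excess remains.

\medskip
\paragraph{\textbf{The class of a stratum}}
Let $k=1$ for the moment. After a logarithmic blowup and a root construction $B\to\Mbar_{g,n}$ there are a semistable curve $\pi\colon X\to B$ and a piecewise linear function $\beta$ on its dual graphs such that
\[
\cL=\omega_\pi\Bigl(-\sum m_ix_i\Bigr)\otimes\cO(\beta)
\]
has non-zero sections only on those fibers where it is trivial. This is the setting of the formula for the logarithmic DR-cycle in \cite{HMPPS}. We arrange that the values of $\beta$ at the vertices of each dual graph are totally ordered,
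\[
0=h_0>h_1>\dots>h_L ,
\]
and call $(B,\beta)$ a \emph{proper balanced model}, see Section~\ref{sec:models}. The $h_i$ are linear forms in the boundary divisors. Let $\nu_i$ be the number of connected components of the subgraph of height $\geq h_i$ that carry no marked pole. We write $[\,\cdot\,]_j$ for the part of degree $j$.

\begin{theorem}\label{thm:introstrata}
The closure $\cZ$ in $B$ of the projectivized stratum of type $\mu$ is smooth and transverse to the boundary, and
\begin{equation}\label{eq:introstrata}
[\cZ]=\Bigl[\,c(-R\pi_*\cL)\cdot\prod_{i=1}^L(1+h_i)^{\nu_{i-1}-\nu_i}\Bigr]_\rho ,
\end{equation}
where $\rho=g-1$ if $\mu$ is holomorphic and $\rho=g$ otherwise.
\end{theorem}

The product is a piecewise polynomial. Without it, the degree $g$ part is the logarithmic DR-cycle \cite{Mol}. So this one combinatorial factor accounts for all extra components of the DR-locus. Theorem~\ref{thm:strata} proves the formula for every $k\geq1$, on the space of canonical covers, and for $k=1$ also with residue conditions. It shows moreover that the terms of higher degree compute all powers of the tautological class on $\cZ$.

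\medskip
\paragraph{\textbf{Hurwitz cycles}}
Suppose that $k=1$ and that no $m_i$ equals $-1$. Let $\fR$ be a partition of the marked points with $m_i\geq0$ into $r$ blocks. We let $\Hur(\mu,\fR)\subset\Mgn$ be the locus of curves with a rational function $f$ that is constant on each block and satisfies $\operatorname{div}(df)=\sum m_ix_i$. All spaces of branched covers of $\bP^1$ with given ramification profiles occur in this way.

On the same model $B$ set $\cN=\cO(\beta-\sum(m_i+1)x_i)$. Take the subgraph of height $\leq h_i$, add one vertex for each block, and join it to the vertices of the subgraph that carry a point of the block. Let $\sigma_i$ be the number of connected components of the result, and put $\sigma_{L+1}=r$.

\begin{theorem}\label{thm:introhur}
The closure of $\Hur(\mu,\fR)$ in $B$ is smooth and transverse to the boundary, and its class is
\begin{equation}\label{eq:introhur}
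\Bigl[\,c(-R\pi_*\cN)\cdot\prod_{i=1}^L(1+h_i)^{\sigma_i-\sigma_{i+1}}\Bigr]_{3g-1+n-r}.
\end{equation}
\end{theorem}

For $\mu=(-3,1^{2g+1})$ this is a closed formula for the hyperelliptic locus in every genus, see Corollary~\ref{cor:hyp}. The two theorems are dual. We construct one complex, and obtain the strata from its kernel and the Hurwitz loci from its cokernel.

\medskip
\paragraph{\textbf{Normal bundles and volumes}}
The construction also applies to the space $\Rub$ of rubber curves, where the degeneracy locus is the multi-scale space $\MS(\mu)$ of \cite{LMS}. Its normal bundle is determined in \cite[Section~4]{MP} up to a sheaf supported on the boundary. We obtain it exactly.

\begin{cor}\label{cor:intronormal}
Let $k=1$, let $\bE$ be the Hodge bundle, and let $\eta=c_1(\cO(1))$. With $\nu_{-1}=0$, the normal bundle of $\MS(\mu)$ in $\Rub$ has Chern class
\[
c(\bE^\vee)\cdot\prod_{i=0}^L(1+\eta+h_i)^{\nu_{i-1}-\nu_i}.
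\]
\end{cor}

The top degree term of our formula is the intersection-theoretic volume itself, with no completion terms (Corollary~\ref{cor:push}). Our proof of smoothness uses no plumbing. It thus reproves that the global residue condition (GRC) of \cite{IVC} suffices for smoothing, and derives the smoothness of $\MS(\mu)$ from its logarithmic description, as asked for in \cite{To2}.

\medskip
\paragraph{\textbf{Method and related work}}
The description of the DR-cycle as a degeneracy class of $R\pi_*\cL$ is taken from \cite{PRvZ,Mol,CH}. The GRC and its derivation from Stokes' theorem are due to \cite{IVC}; it is treated as a condition on periods over a general base in \cite{charp}. The filtration of homology by levels is used in \cite{CMZ}. Correcting a map of bundles along the boundary is also an old idea, see \cite{Est} for hyperelliptic curves of genus three and \cite{HL} for main components in genus one.

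Our new ingredient is that the residue theorem on the parts of the curve above each height defines a global quotient $Q$ of $R^1\pi_*\cL$. This sheaf has projective dimension at most one and depends only on the level graphs. Passing to the kernel therefore leaves us with a map of vector bundles whose Chern classes we know (Section~\ref{sec:complex}). A count of periods then shows that this map degenerates transversally (Sections~\ref{sec:strata} and~\ref{sec:hurwitz}).

\medskip
\paragraph{\textbf{An example: the stratum $\mu=(a,-a)$ in genus one}}
Let $\delta\subset\Mbar_{1,2}$ be the divisor where both points lie on a rational tail. There $h_1=-\delta$, $\nu_0=1$ and $\nu_1=0$, so the product in \eqref{eq:introstrata} is $1-\delta$. The first factor contributes the DR-cycle $\frac{a^2}{2}(\psi_1+\psi_2)-\lambda$. Since $\psi_i=\lambda+\delta$, the total is $(a^2-1)(\lambda+\delta)$, the known class of the closure of the locus of non-zero $a$-torsion points. Section~\ref{sec:examples} contains further examples.

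\section{Balanced models}\label{sec:models}

We work over $\bC$, with rational Chow groups, and assume $n\geq1$ and $2g-2+n>0$. We fix $k\geq1$ and $\mu$ with $\sum m_i=k(2g-2)$, and put $a_i=m_i+k$.

\subsection{Canonical covers}
Let $G=\bZ/k$ and fix a faithful character $\chi$. A subscript $\chi$ denotes the $\chi$-isotypic part, and an \emph{eigensection} is a section in that part. For a point $x$ over $x_i$ in a $G$-cover put $m_x=a_i/\gcd(a_i,k)-1$.

Let $\Adm$ be the stack of connected admissible $G$-covers $X\to C$ of stable $n$-pointed curves of genus $g$ with the following property: the stabilizer of each $x$ over $x_i$ has order $k/\gcd(a_i,k)$ and acts by $\chi$ on the fiber of $\omega_X(-m_xx)$ at $x$. We mark all these points $x$ on $X$. The stack $\Adm$ is smooth and finite over $\Mbar_{g,n}$ on coarse spaces. It has local coordinates given by the equisingular $G$-deformations and one smoothing parameter for each orbit of nodes of $X$, see \cite{ACV}. For $k=1$ it is $\Mbar_{g,n}$.

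A smooth cover has a nowhere vanishing eigensection of $\omega_X(-\sum m_xx)$ exactly if it is the canonical cover of a primitive $k$-differential of type $\mu$, see \cite{kdiff}. The locus of these covers is a $G$-gerbe over the projectivized primitive stratum in $\Mgn$. Non-primitive components are primitive for a divisor of $k$, so we need not treat them separately.

\subsection{Heights}
Let $B\to\Adm$ be a log \'etale map from a smooth Deligne--Mumford stack with normal crossing boundary, and assume it is an isomorphism on the interior. Let $\pi\colon X\to B$ be a semistable $G$-curve obtained from the universal cover by subdividing edges. Let $\beta$ be a $G$-invariant Cartier divisor on $X$ supported over the boundary, that is, a piecewise linear function with slope zero on the legs.

We will use the following local description. Let $b\in B$, let $t_1,\dots,t_s$ be local equations of the boundary divisors $D_1,\dots,D_s$ at $b$, and let $\Gamma$ be the dual graph of $X_b$. Each vertex $v$ has a \emph{height} $\beta(v)\in\bZ^s$ such that $t^{-\beta(v)}$ generates $\cO(\beta)$ along the smooth locus of the component $X_v$. Each node $e$ has an equation $xy=t^{\ell_e}$. We can name its ends $v$ and $w$, with coordinates $x$ and $y$, so that
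\begin{equation}\label{eq:node}
\beta(v)-\beta(w)=\kappa_e\ell_e,\qquad \kappa_e\in\bZ_{\geq0},
\end{equation}
and then $\cO(\beta)$ is generated at the node by $t^{-\beta(v)}x^{\kappa_e}=t^{-\beta(w)}y^{-\kappa_e}$. We call $v$ the upper and $w$ the lower end, and put $\beta(e)=\beta(w)$. The edge is \emph{horizontal} if $\kappa_e=0$ and \emph{vertical} otherwise. For horizontal edges we choose the lower ends $G$-invariantly. We identify $h\in\bZ^s$ with the divisor $\sum h_jD_j$.

\begin{definition}\label{def:model}
The pair $(B,\beta)$ is a \emph{model} if at every point the heights are totally ordered in the componentwise order of $\bZ^s$. We list the distinct heights as $h_0>\dots>h_L$. The model is \emph{proper} if $B$ has a projective coarse space. It is \emph{balanced} if $h_0=0$ and the line bundle
\[
\cL=\omega_\pi\Bigl(-\sum m_xx\Bigr)\otimes\cO(\beta)
\]
has the following property: whenever $\cL_b$ has a non-zero eigensection, $X_b$ is stable and the section vanishes nowhere.
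\end{definition}

The maximum $h_0$ is a global divisor on $B$. For a balanced model, $H^0(X_b,\cL)_\chi$ has dimension at most one, because $X_b$ is connected. Balanced models pull back to balanced models under smooth subdivisions and roots. The right-hand sides of our formulas are compatible with such pullbacks, so the formulas are identities in the logarithmic Chow ring.

\begin{prop}\label{prop:exist}
Proper balanced models exist.
\end{prop}

\begin{proof}
Choose a non-degenerate stability condition $\theta$ of degree zero with $|\theta|<1/2$ on all subcurves. By \cite[Section~1.6]{HMPPS} there are a log modification of $\Mbar_{g,n}$, a quasi-stable curve $C^\theta$ over it and a piecewise linear function $\alpha$ such that
\[
\cL^\theta=\omega^{\otimes k}\Bigl(-\sum m_ix_i\Bigr)\otimes\cO(\alpha)
\]
is $\theta$-stable on each fiber and has degree one on unstable components. In particular its degree on a proper subcurve $Y$ is less than the number of nodes joining $Y$ to its complement. A non-zero section on a fiber therefore cannot vanish identically on any component. Since the total degree is zero, the section vanishes nowhere, and the fiber is stable. For $k=1$ we take $\beta=\alpha$.

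For $k>1$ pull these data back to $\Adm$ and subdivide the universal cover so that it is a $G$-cover of $C^\theta$. After taking roots along the boundary, $\alpha/k$ is integral at the vertices. On each edge where its slope $q$ is not an integer, insert a vertex, and replace $\alpha/k$ by the convex function with slopes $\lfloor q\rfloor$ and $\lceil q\rceil$ and the same values at the ends. A further root makes the new vertices integral. Call the result $\beta$.

The bundle $\cL$ has degree one on each new component. Since $k\beta\leq\alpha$, there is a map from $\cL^{\otimes k}$ to the pullback of $\cL^\theta$. It is zero on the new components and generically an isomorphism on the old ones. A non-zero eigensection $\omega$ of $\cL_b$ is non-zero on some old component, because a section of $\cO_{\bP^1}(1)$ with two zeros vanishes. So the image of $\omega^k$ descends to a non-zero section of $\cL^\theta_b$, and hence vanishes nowhere. It follows that $X_b$ has no new components and is stable, and that $\omega$ has no zeros.

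Finally subdivide the cones so that the heights are totally ordered, pass to a smooth projective refinement, and subtract $h_0$ from $\beta$.
\end{proof}

\section{The residue complex}\label{sec:complex}

In this section $(B,\beta)$ is any model, and $\cL=\omega_\pi(-\sum m_xx)\otimes\cO(\beta)$ for arbitrary $G$-invariant integers $m_x$. We assume nothing about sections of $\cL$. The \emph{poles} are the marked points with $m_x<0$. We fix a set $\fR$ of $r$ disjoint non-empty sets of poles, called \emph{blocks}, with $r=0$ if $k>1$. The remaining poles are \emph{free}. The residue condition $\fR$ asks that the residues in each block sum to zero.

\subsection{The extended level graph}
Fix $b\in B$. We enlarge $\Gamma$ to a graph $\Gamma^+$ by adding one vertex for each block and one more vertex $*$. Each pole becomes an edge $e$. Its lower end is the vertex $w$ that carries the pole, its upper end is the vertex of its block, or $*$ if it is free, and $\beta(e)=\beta(w)$.

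For $-1\leq i\leq L$ let $\Gamma_i^+$ consist of the new vertices together with all vertices and edges of heights $h_0,\dots,h_i$. Put
\[
\nu_i=\dim H_0(\Gamma^+_i,*)_\chi .
\]
So $\nu_{-1}=r$. For $k=1$, $\nu_i$ counts the components of $\Gamma_i^+$ that do not contain $*$. For $k>1$ it counts the free $G$-orbits of such components.

Let $E_i$ be the set of edges of height $h_i$. We orient each edge from its lower to its upper end. Let $W_i\subset\bC^{E_i}$ be the projection of $H_1(\Gamma_i^+)$, so that
\begin{equation}\label{eq:W}
W_i\cong H_1(\Gamma^+_i)/H_1(\Gamma^+_{i-1}),\qquad W:=\bigoplus_i W_i\subset\bC^{E(\Gamma^+)}.
\end{equation}
A vector lies in $W_i$ if and only if its boundary sums to zero on each component of $\Gamma_i^+\setminus E_i$ not containing $*$. These components are the single vertices of height $h_i$ and the components of $\Gamma^+_{i-1}$. For a vector of residues at the lower ends, the first kind gives the residue theorem. The second kind gives the GRC of \cite{IVC}, in the form of \cite{CMZ} if $r>0$.

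On a neighborhood of $b$ consider the map of vector bundles
\[
\partial\colon C_1=\bigoplus_{e\in E(\Gamma^+)}\cO(\beta(e))\cdot e\longrightarrow C_0=\bigoplus_{v\neq*}\cO(\beta(v))\cdot v .
\]
It sends an edge to its upper end minus its lower end, with $*$ read as zero, and uses the inclusions $\cO(h)\subset\cO(h')$ for $h\leq h'$. In $C_0$ we give the block vertices the height $h_0$. Let $\cW=\ker\partial$ and $Q=\coker\partial$.

\begin{lemma}\label{le:forest}
The sheaf $\cW$ is a subbundle of $C_1$. In the bases $t^{-\beta(e)}e$ its restriction to the boundary stratum through $b$ is the constant subbundle with fiber $W$. In particular $Q$ has projective dimension at most one.
\end{lemma}

\begin{proof}
Choose a spanning forest $F$ of $\Gamma^+$ that meets every $\Gamma^+_i$ in a spanning forest, by adding edges in order of decreasing height. Each edge $e\notin F$ closes a cycle $\gamma_e$, all of whose edges have height at least $\beta(e)$. Hence $t^{-\beta(e)}\gamma_e$ lies in $C_1$. These elements and the $t^{-\beta(e)}e$ with $e\in F$ form a basis of $C_1$. The map $\partial$ kills the former and is injective on the span of the latter. So the former are a basis of $\cW$, and $\im\partial\cong C_1/\cW$ is free. Setting $t=0$ in $t^{-\beta(e)}\gamma_e$ keeps exactly the edges of $\gamma_e$ of height $\beta(e)$. The resulting vectors form a basis of $W$.
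\end{proof}

\subsection{The modification}
Summing residues over the blocks defines a map $R\pi_*\cL\to\cO(h_0)^r$. Let $\cP$ be its cone, formed at the level of complexes and shifted by $-1$.

Near $b$ choose a $G$-invariant union $A$ of disjoint sections through smooth unmarked points, such that $A$ meets every component of $X_b$ and $R^1\pi_*\cL(A)=0$. Then $\cP$ is represented by
\[
d\colon P_0=\pi_*\cL(A)\longrightarrow P_1=\bigoplus_{p\in A}\cO(\beta(p))\oplus\cO(h_0)^r .
\]
Here $\beta(p)$ is the height of the component containing $p$, and $d$ records the residues along $A$ and the block sums. Let $\tr\colon P_1\to C_0$ add up the entries of the points on each component, and be the identity on the last summand. This map is surjective.

For $\omega\in P_0$ and a node $e$, write $\omega=t^{-\beta(e)}y^{-\kappa_e}\Phi(x,y)\,dy/y$ with $\Phi$ holomorphic, and put
\[
\per_e(\omega)=\frac1{2\pi i}\oint_{|y|=\mathrm{const}}\omega\ \in\ \cO(\beta(e)).
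\]
For a pole $e$ let $\per_e(\omega)$ be the residue. On the boundary stratum, the coefficient of $t^{-\beta(e)}$ in $\per_e(\omega)$ is the residue at the lower end $w$ of the meromorphic differential
\[
\omega_w:=t^{\beta(w)}\omega|_{X_w}.
\]
We obtain a map $\per\colon P_0\to C_1$. Cut a nearby smooth fiber along the vanishing cycles. The residue theorem on the pieces gives
\begin{equation}\label{eq:stokes}
\tr\circ\, d=\partial\circ\per .
\end{equation}
So the image of $\tr\circ\,d$ lies in $\im\partial$. This holds analytically, and hence algebraically by faithful flatness. Thus $\tr$ induces a $G$-equivariant surjection
\begin{equation}\label{eq:quot}
H^1(\cP)\longrightarrow Q .
\end{equation}

These quotients glue. Indeed, \eqref{eq:quot} does not change if we enlarge $A$, so it is independent of $A$. The graph at a nearby point $b'$ arises by contracting the edges for which $t^{\ell_e}$ is a unit at $b'$. By \eqref{eq:node} the two ends of such an edge have the same height near $b'$. The contraction therefore induces an isomorphism on $\coker\partial$, and it commutes with $\tr$. Hence $Q$ and \eqref{eq:quot} are defined on all of $B$.

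\begin{definition}
The \emph{residue complex} $\cK=\cK(\cL,\fR)$ is the cone of the map $\cP\to Q[-1]$ given by \eqref{eq:quot}, shifted by $-1$.
\end{definition}

If $F_0\to F_1$ is a complex of vector bundles representing $\cP$, then $\cK$ is represented by $F_0\to\ker(F_1\to Q)$. By Lemma~\ref{le:forest} this is again a map of vector bundles. On a proper model $F_0$ and $F_1$ can be chosen globally, since $B$ has the resolution property \cite{Kre}.

\begin{prop}\label{prop:local}
Choose one point $p_v\in A$ on each component, and let $A'$ be the rest of $A$. Near $b$ the complex $\cK$ is represented by
\begin{equation}\label{eq:localK}
\pi_*\cL(A)\longrightarrow\bigoplus_{p\in A'}\cO(\beta(p))\oplus C_1/\cW,\qquad
\omega\mapsto\bigl((\Res_p\omega)_p,\ \per\omega\bigr).
\end{equation}
If $T$ is the spectrum of an Artinian local ring mapping to the boundary stratum at $b$, then $H^0(\cK_T)$ consists of those $\omega\in H^0(X_T,\cL)$ whose vector of residues lies in $W\otimes\cO_T$.
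\end{prop}

\begin{proof}
The coordinates at $A'$ and the map $\tr$ identify $P_1$ with $\bigoplus_{A'}\cO(\beta(p))\oplus C_0$. The kernel of $P_1\to Q$ is obtained by replacing $C_0$ with $\im\partial\cong C_1/\cW$. Now \eqref{eq:stokes} gives \eqref{eq:localK}. By Lemma~\ref{le:forest}, an element of the kernel over $T$ is a section of $\cL(A)$ that has no poles on $A'$ and has residue vector in $W\otimes\cO_T$. By \eqref{eq:stokes} it has no poles at the $p_v$ either.
\end{proof}

\subsection{Chern classes}
The map $\partial$ depends only on the dual graph with its lengths, heights and $G$-action. So $Q$ is pulled back from the Artin fan of the cone stack over which these tropical curves are defined, see \cite{CCUW}. The charts of this Artin fan are the stacks $[\mathbb A^s/\mathbb G_m^s]$. Restriction to their closed points identifies its rational Chow ring with the ring of piecewise polynomials \cite{MPS,PRSS}.

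\begin{prop}\label{prop:class}
The difference $[\cK_\chi]-[(R\pi_*\cL)_\chi]$ is pulled back from a class on the Artin fan whose restriction to the closed point of the chart at $b$ is
\[
\sum_{i=0}^L(\nu_i-\nu_{i-1})\,[\cO(h_i)].
\]
In particular $\rk\cK_\chi=\rk(R\pi_*\cL)_\chi+\nu_L-r$, and
\[
c(-\cK_\chi)=c\bigl(-(R\pi_*\cL)_\chi\bigr)\cdot\prod_{i=0}^L(1+h_i)^{\nu_{i-1}-\nu_i}.
\]
\end{prop}

\begin{proof}
By construction $[\cK]-[R\pi_*\cL]=[Q]-r[\cO(h_0)]$, and on the chart we have $[Q]=[C_0]-[C_1]+[\cW]$. The block vertices cancel the term $r[\cO(h_0)]$. Let $V_i$ be the set of vertices of $\Gamma$ of height $h_i$. By Lemma~\ref{le:forest}, at the closed point $\cO(h_i)$ then occurs with multiplicity the virtual $G$-representation $\bC^{V_i}-\bC^{E_i}+W_i$. Comparing the Euler characteristics of $\Gamma_i^+$ and $\Gamma^+_{i-1}$ and using \eqref{eq:W}, this equals $H_0(\Gamma_i^+,*)-H_0(\Gamma^+_{i-1},*)$. Take $\chi$-parts.
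\end{proof}

\section{Strata as degeneracy loci}\label{sec:strata}

We return to a balanced model of type $\mu$, with residue conditions $\fR$ allowed if $k=1$. Put $\varepsilon=\nu_L$. So $\varepsilon=1$ if $k=1$ and there is no free pole, and $\varepsilon=0$ otherwise. Put
\[
\rho=g+r-\varepsilon .
\]
On a smooth fiber the $\chi$-part of $\cL$ descends to a line bundle of degree zero on $C$. Hence $\rk\cK_\chi=1-\rho$. By Proposition~\ref{prop:local} the fibers of $\cK_\chi$ have kernels of dimension at most one. Let $\cZ\subset B$ be the degeneracy scheme where the kernel is non-zero, let $\cF$ be the kernel line bundle on $\cZ$, and let $\eta=c_1(\cF^\vee)$.

\begin{theorem}\label{thm:strata}
The stack $\cZ$ is smooth of codimension $\rho$, or empty, and it is transverse to all boundary strata. It is the closure of the locus of canonical covers of primitive $k$-differentials of type $\mu$ that satisfy $\fR$. Its normal bundle has Chern class
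\begin{equation}\label{eq:normal}
c(\bE^\vee)\cdot\prod_{i=0}^L(1+\eta+h_i)^{\nu_{i-1}-\nu_i},
\end{equation}
where $\bE$ is the Hodge bundle of the genus $g$ curve. If the model is proper, then for all $u\geq0$ we have in $\mathrm{CH}^*(B)$
\begin{equation}\label{eq:main}
\eta^u\cap[\cZ]=\Bigl[\,c\bigl(-(R\pi_*\cL)_\chi\bigr)\cdot\prod_{i=1}^L(1+h_i)^{\nu_{i-1}-\nu_i}\Bigr]_{\rho+u}.
\end{equation}
\end{theorem}

Theorem~\ref{thm:introstrata} is the case $k=1$, $r=u=0$. We prepare the proof by two lemmas, which we will use again for Hurwitz loci.

\begin{lemma}\label{le:porteous}
Let $F\to F'$ be a map of vector bundles on $B$ whose kernels on fibers have dimension at most one. Put $\rho=\rk F'-\rk F+1$, and let $\cZ$, $\cF$, $\eta$ be defined as above. Suppose that for each $b\in\cZ$, with boundary stratum $S$, the Zariski tangent space $T_b(\cZ\cap S)$ has codimension at least $\rho$ in $T_bS$.

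Then $\cZ$ is smooth of codimension $\rho$, transverse to the strata, and equal to the closure of its interior part. Its normal bundle has the class $[\cO]+[\cF^\vee\otimes(F'-F)]$, and $\eta^u\cap[\cZ]=c_{\rho+u}(F'-F)$.
\end{lemma}

\begin{proof}
Near a point of $\cZ$ we can split off an isomorphism and assume that $F$ has rank one. Then $\cZ$ is cut out by $\rho$ functions, and by hypothesis their differentials are independent on $T_bS$. This proves the first three claims. Globally, $\cZ$ is isomorphic to the zero scheme of the tautological section of $F'(1)$ on the bundle of lines $\bP(F)$, and this section is regular. The normal bundle is therefore $\cF^\vee\otimes\coker(F\to F')|_\cZ$. Pushing forward $c_1(\cO(1))^u\,c_{\mathrm{top}}(F'(1))$ gives the last formula, see \cite[Section~14.4]{Ful}.
\end{proof}

Now let $b$ be a point at which $\cL_b$ has a nowhere vanishing eigensection $\omega$. Let $S$ be its stratum, of codimension $s$. The curve $X_b$ is stable, and the divisor of $\omega_v$ is supported on the special points of $X_v$. The order of $\omega_v$ is $m_x$ at a marking, $\kappa_e-1$ at an upper end and $-\kappa_e-1$ at a lower end. Let $P_v$ be the set of special points where $\omega_v$ has a pole, and $Z_v$ the set of the other special points. The orders, each increased by one, sum to the degree of the log canonical bundle of $X_v$. This is positive, so $Z_v\neq\emptyset$.

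We recall the infinitesimal form of period coordinates. First-order deformations of the pointed curve $X_v$ with $\omega_v$ that preserve the orders are classified by $\mathbb H^1$ of the Lie derivative $T_{X_v}(-Z_v-P_v)\to\Omega_{X_v}(-\operatorname{div}\omega_v)$. Contraction with $\omega_v$ identifies this complex with a de Rham complex that computes $H^1(X_v\setminus P_v,Z_v)$. The class of a deformation is the variation $\delta[\omega_v]$ of the periods.

Let $U$ be the space of first-order deformations $\delta$ of $(b,\omega)$, where $b$ moves in $S$ and $\omega$ remains an eigensection of $\cL$. Define
\[
\Pi\colon U\oplus\bC^s\to\Bigl(\bigoplus_vH^1(X_v\setminus P_v,Z_v)\Bigr)_\chi,\qquad
\Pi(\delta,\lambda)_v=\delta[\omega_v]-\langle\beta(v),\lambda\rangle[\omega_v].
\]
Write $E^h$ and $E^{\mathrm{vert}}$ for the sets of horizontal and vertical edges of $\Gamma$.

\begin{lemma}\label{le:rigid}
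The kernel of $\Pi$ has dimension at most $|E^h/G|$.
\end{lemma}

\begin{proof}
Let $(\delta,\lambda)$ be in the kernel. Then the deformation of each pointed curve $X_v$ is trivial. In its unique trivialization we have $\delta\omega_v=\langle\beta(v),\lambda\rangle\,\omega_v$.

The equation $xy=t^{\ell_e}$ of a node determines the element $\tau_e=\partial_x\otimes\partial_y$ in the product of the two tangent lines. The pair $(\delta,\lambda)$ gives the logarithmic tangent vector $\delta b+\sum\lambda_jt_j\partial_{t_j}$ of $B$. Its image in the logarithmic tangent space of $\Adm$ has no equisingular part. Its component along the smoothing parameter of $e$ is
\[
\theta_e=\delta\log\tau_e+\langle\ell_e,\lambda\rangle .
\]
Let $e$ be vertical, with upper end $v$ and lower end $w$. By the form of the generator of $\cO(\beta)$, the leading term of $\omega_w$ at the node divided by that of $\omega_v$ is $-\tau_e^{\kappa_e}$. Hence
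\[
\kappa_e\,\delta\log\tau_e=\langle\beta(w)-\beta(v),\lambda\rangle=-\kappa_e\langle\ell_e,\lambda\rangle ,
\]
and so $\theta_e=0$. Suppose the $\theta_e$ vanish for the horizontal edges too. Since $B\to\Adm$ is log \'etale, we get $\delta b=0$ and $\lambda=0$, and then $\delta\omega=0$. So the kernel injects into $\bC^{E^h/G}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strata}]
Let $b\in\cZ$ and let $\omega$ span the kernel. By Proposition~\ref{prop:local}, the tangent space $U'$ of the total space of $\cF$ over $\cZ\cap S$ is the subspace of $U$ on which the variation of the residue vector lies in $W$. Since $W$ is graded by height, all elements of $\Pi(U'\oplus\bC^s)$ have residue vector in $W$. They also have opposite residues at the two ends of each horizontal edge. The kernel of the residue map on $H^1(X_v\setminus P_v,Z_v)$ is $H^1(X_v,Z_v)$.

The stabilizer of a horizontal edge preserves the non-zero residue of $\omega$ there and acts on $\omega$ by $\chi$, so it is trivial. Thus $|E^h/G|=\dim(\bC^{E^h})_\chi$, and Lemma~\ref{le:rigid} gives
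\begin{equation}\label{eq:count}
\dim U'+s\leq\dim\Bigl(W\oplus\bigoplus_vH^1(X_v,Z_v)\oplus\bC^{E^h}\Bigr)_\chi .
\end{equation}

Let $V$ and $E$ be the sets of vertices and edges of $\Gamma$. Let $P$ be the set of marked poles and $Z$ the set of other marked points of $X_b$. As virtual $G$-representations we have, by \eqref{eq:W} and because $Z_v\neq\emptyset$,
\begin{align*}
W&=\bC^E+\bC^P-\bC^V-\bC^r+H_0(\Gamma^+,*),\\
\bigoplus_vH^1(X_v,Z_v)&=\bigoplus_vH^1(X_v)+\bC^{E^{\mathrm{vert}}}+\bC^Z-\bC^V .
\end{align*}
So the representation in \eqref{eq:count} equals
\[
\Bigl(\bigoplus_vH^1(X_v)-2\,\bC^V+2\,\bC^E+\bC^{P\sqcup Z}\Bigr)-\bC^r+H_0(\Gamma^+,*).
\]
The bracket is minus the equivariant Euler characteristic of the complement of the nodes and markings in $X_b$. The group $G$ acts freely on this complement, and the quotient has Euler characteristic $2-2g-n$. Hence the right-hand side of \eqref{eq:count} is $2g-2+n-r+\varepsilon$. We conclude that
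\[
\dim T_b(\cZ\cap S)=\dim U'-1\leq 3g-3+n-s-\rho=\dim S-\rho .
\]

So Lemma~\ref{le:porteous} applies to $\cK_\chi$. Its local assertions need only local representatives. At an interior point, the condition that the residues lie in $W$ is the condition $\fR$. So the interior part of $\cZ$ is the stated locus. Formula \eqref{eq:main} follows from Proposition~\ref{prop:class} and $h_0=0$.

Over $\cZ$ we have $\cL\cong\pi^*\cF$, where $G$ acts on $\cF$ by $\chi$. Hence $(R\pi_*\cL)_\chi=\cF\otimes(\cO-\bE^\vee)$ in K-theory. The normal bundle has the class $[\cO]-[\cF^\vee\otimes\cK_\chi]$, and Proposition~\ref{prop:class} gives \eqref{eq:normal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intronormal}]
The stack $\Rub$ is smooth and log \'etale over $\Mbar_{g,n}$, and it carries a piecewise linear function with totally ordered values on its stable curve \cite{To2}. Normalize this function by $h_0=0$. The open substack on which $\cL$ has multidegree zero is a balanced model. By \cite{To2} it contains $\MS(\mu)$ as the closed substack defined by the GRC, and $\MS(\mu)$ is reduced by \cite{LMS}. By Proposition~\ref{prop:local} the smooth stack $\cZ$ has the same points, so $\cZ=\MS(\mu)$. The line bundle $\cF$ is spanned by the top level differential, so it is $\cO(-1)$. Now apply \eqref{eq:normal}.
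\end{proof}

Let $\overline{\mathcal H}_k(\mu)$ be the closure of the primitive stratum in the projectivized bundle of $k$-differentials over $\Mbar_{g,n}$ with the prescribed poles allowed. Let $\zeta=c_1(\cO(1))$ on this bundle. We denote by $p$ the maps from $B$ and from $\overline{\mathcal H}_k(\mu)$ to $\Mbar_{g,n}$.

\begin{cor}\label{cor:push}
For a proper balanced model and all $u\geq0$,
\[
p_*\bigl(\zeta^u\cap[\overline{\mathcal H}_k(\mu)]\bigr)=k^{u+1}\,p_*\Bigl[\,c\bigl(-(R\pi_*\cL)_\chi\bigr)\prod_{i=1}^L(1+h_i)^{\nu_{i-1}-\nu_i}\Bigr]_{\rho+u}.
\]
\end{cor}

\begin{proof}
Since $h_0=0$, there is a map $\cO(\beta)\to\cO$ that is generically an isomorphism on the top level components. So the $k$-th power of a generator of $\cF$ descends to a $k$-differential that is non-zero on each fiber. This defines a map $\cZ\to\overline{\mathcal H}_k(\mu)$ of degree $1/k$, under which $\zeta$ pulls back to $k\eta$. Apply \eqref{eq:main}.
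\end{proof}

For $u=0$ this is the class of the closure of the stratum in $\Mbar_{g,n}$. For $u=3g-3+n-\rho$ it is the intersection-theoretic volume of the primitive stratum. For $k=2$ and odd $m_i\geq-1$, that number is the Masur--Veech volume up to the explicit factor of \cite{CMS}.

\section{Hurwitz loci as degeneracy loci}\label{sec:hurwitz}

Let $k=1$, let $\mu$ and $\fR$ be as in Theorem~\ref{thm:introhur}, and let $(B,\beta)$ be a proper balanced model of type $\mu$. Recall that $\cN=\cO(\beta-\sum a_ix_i)$, so $\cL=\cN\otimes\omega_\pi(\sum x_i)$. We apply Section~\ref{sec:complex} to the Serre dual
\[
\cL'=\omega_\pi\otimes\cN^\vee=\omega_\pi\Bigl(\sum a_ix_i\Bigr)\otimes\cO(-\beta).
\]
Its height function is $-\beta$. Its poles are the points with $m_i\geq0$, and these are partitioned by $\fR$, so there is no free pole. Let $\cK'=\cK(\cL',\fR)$, and let $W'$ be the corresponding space \eqref{eq:W}.

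The bundle $\cL'$ has degree $4g-4+n$, so $\cK'$ has rank $3g-2+n-r$. Represent $\cK'$ by a map of vector bundles $F_0\to F_1$, and consider the transpose
\[
\varphi\colon F_1^\vee\longrightarrow F_0^\vee .
\]
Its expected codimension of degeneracy is $\rho'=3g-1+n-r$.

Each edge $e$ of the extended graph of $\cL'$ determines a point $q_e$ of the normalization of $X_b$, namely its lower end for $-\beta$. So $q_e$ is a marked point with $m_i\geq0$, or the upper end for $\beta$ of a vertical node, or one branch of a horizontal node.

\begin{lemma}\label{le:functions}
Let $T$ be as in Proposition~\ref{prop:local}. The kernel of $\varphi_T$ consists of the pairs $(f,c)$ of the following kind. The vector $c=(c_e)$ lies in the annihilator $W'^\perp\otimes\cO_T$. The tuple $f=(f_v)$ is a meromorphic section of $\cN$ on $X_T$, given by functions $f_v$ with $f_v(p_v)=0$, which becomes regular once we subtract $c_e$ on the branch at $q_e$, for each $e$.

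The map $(f,c)\mapsto(df_v)$ is an injection of this kernel into $H^0(X_T,\cL)$.
\end{lemma}

\begin{proof}
By \eqref{eq:localK} an element of the kernel is a tuple $(\phi_p)_{p\in A'}$ together with $c\in W'^\perp\otimes\cO_T$ such that
\[
\sum_{p\in A'}\phi_p\Res_p\omega'+\sum_ec_e\Res_{q_e}\omega'=0\qquad\text{for all }\omega'\in H^0(X_T,\cL'(A)).
\]
Put $\phi_{p_v}=0$. The $\phi_p$ and $c_e$ are principal parts for the bundle $\cN(-A)$, and the left-hand side is the Serre pairing of $\omega'$ with their class in $H^1(X_T,\cN(-A))$. So the condition says that these are the principal parts of a global meromorphic section $f$. This section is unique, because $H^0(\cN(-A))$ is dual to $H^1(\cL'(A))=0$. This proves the first claim.

The relative differential maps $\cN$ to $\cL$ and kills constants on branches, so $(df_v)$ is a section of $\cL$. If it is zero, then each $f_v$ is constant, hence zero. Then the section equal to $c_e$ on the branch at $q_e$, and to zero on any other branch through that point, is regular. If $q_e$ is a marked point or the upper end of a vertical node, regular sections of $\cN$ vanish at $q_e$. At a horizontal node they take equal values on the two branches. In each case $c_e=0$.
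\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:introhur}]
By Lemma~\ref{le:functions} and since the model is balanced, the kernels of $\varphi$ on fibers have dimension at most one. Let $\cZ'$ be its degeneracy scheme. At an interior point $W'^\perp$ consists of the vectors that are constant on each block. So the interior part of $\cZ'$ is $\Hur(\mu,\fR)$.

Let $b\in\cZ'$ lie in a stratum $S$ of codimension $s$, and let $(f,c)$ span the kernel. Then $X_b$ is stable and $\omega=df$ is a nowhere vanishing section of $\cL_b$. Exact differentials have no residues, so $\Gamma$ has no horizontal edges. The points $q_e$ are therefore exactly the points of the sets $Z_v$, and $c_e$ is the value of $f_v$ at $q_e$.

Let $U'$ be the tangent space at $(b,f,c)$ of the total space of the kernel over $\cZ'\cap S$. It injects into $U$ by Lemma~\ref{le:functions}, and $\Pi$ is injective by Lemma~\ref{le:rigid}. The periods of $df_v$ are the differences of the values of $f_v$ on $Z_v$. So for $(\delta,\lambda)\in U'\oplus\bC^s$, the class $\Pi(\delta,\lambda)$ is the image of the vector with entries
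\[
\delta c_e-\langle\beta(v),\lambda\rangle\,c_e\qquad(q_e\in Z_v)
\]
under the maps $\bC^{Z_v}\to H^1(X_v\setminus P_v,Z_v)$. This vector lies in $W'^\perp$, because $W'$ is graded by height.

Apart from the isolated vertex $*$, the extended graph is connected and has $|V|+r$ vertices. Hence $\dim W'^\perp=|V|+r-1$. The characteristic vectors of the sets $Z_v$ lie in $W'^\perp$, by the conditions defining $W'$ at single vertices. They are $|V|$ independent vectors, and they map to zero in cohomology. It follows that $\dim U'+s\leq r-1$, that is,
\[
\dim T_b(\cZ'\cap S)\leq r-2-s=\dim S-\rho'.
\]

By Lemma~\ref{le:porteous}, $\cZ'$ is smooth, transverse to the boundary and equal to the closure of $\Hur(\mu,\fR)$. Its class is $c_{\rho'}(F_0^\vee-F_1^\vee)=c_{\rho'}(\cK'^\vee)$. By Serre duality $[R\pi_*\cL']^\vee=-[R\pi_*\cN]$. The heights of $-\beta$ in decreasing order are $-h_L,\dots,-h_0$, and the numbers $\nu_{-1},\nu_0,\dots,\nu_L$ for $\cL'$ are $\sigma_{L+1},\sigma_L,\dots,\sigma_0$. Dualizing Proposition~\ref{prop:class} gives \eqref{eq:introhur}.
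\end{proof}

\begin{cor}\label{cor:hyp}
Let $g\geq2$ and $\mu=(-3,1^{2g+1})$, and let $\fR$ consist of the $2g+1$ simple zeros as single blocks. Let $p\colon B\to\Mbar_g$ be the forgetful map. The stack class of the closure of the hyperelliptic locus in $\Mbar_g$ is
\[
\frac1{(2g+2)!}\;p_*\Bigl[\,c(-R\pi_*\cN)\prod_{i=1}^L(1+h_i)^{\sigma_i-\sigma_{i+1}}\Bigr]_{3g}.
\]
\end{cor}

\begin{proof}
Here $\Hur(\mu,\fR)$ parametrizes hyperelliptic curves with an ordering of their Weierstrass points.
\end{proof}

\section{Examples and outlook}\label{sec:examples}

For $k=1$ the first factor in both theorems is expanded by Grothendieck--Riemann--Roch, as in \cite{Mum,Mol}. Let $K=c_1(\omega_\pi)$. Let $\iota$ be the inclusion of the scheme of nodes, with cotangent classes $\psi,\psi'$. For a line bundle $\mathcal M$ on $X$ with first Chern class $M$,
\[
\ch(R\pi_*\mathcal M)=\pi_*\Bigl[e^{M}\Bigl(\frac{K}{e^K-1}+\sum_{j\geq1}\frac{B_{2j}}{(2j)!}\,\iota_*\frac{\psi^{2j-1}+\psi'^{\,2j-1}}{\psi+\psi'}\Bigr)\Bigr].
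\]
In degree one this reads $c_1(R\pi_*\mathcal M)=\lambda+\frac12\pi_*\bigl(M(M-K)\bigr)$. Divisor classes on $\Mbar_{g,n}$ can be computed away from codimension two. There $\beta$ is the twist that makes the multidegree of $\cL$ zero.

\medskip
\paragraph{\textbf{The stratum $\mu=(2)$ in genus two}}
Over $\delta_1$ the function $\beta$ is $-1$ on the component with the marked point and $0$ on the other. We have $\nu_0=\nu_1=1$, so the product is trivial. For $M=c_1(\cL)$ we find $\pi_*(M(M-K))=-6\psi+2\delta_1$. Theorem~\ref{thm:introstrata} gives $3\psi-\lambda-\delta_1$, the class of the Weierstrass divisor.

\medskip
\paragraph{\textbf{The stratum $\mu=(3,-1)$ in genus two}}
This stratum is empty by the residue theorem, so \eqref{eq:introstrata} is a relation. On curves with rational tails there is one boundary divisor $\delta\cong\mathcal M_{2,1}$, and the product is $1-3\delta$. The relation reads
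\[
c_2(-R\pi_*\cL)=3\,\delta\cdot c_1(-R\pi_*\cL).
\]
The restriction of $c_1(-R\pi_*\cL)$ to $\delta$ is $3\psi-\lambda$. So the DR-cycle is three times the Weierstrass locus in $\delta$, as predicted by the star graph formula of \cite{FP18,HS}.

\medskip
\paragraph{\textbf{A Hurwitz locus in genus zero}}
Take $\mu=(-3,1,0,0)$ with blocks $\{2\}$ and $\{3,4\}$. The locus is the single point of $\mathcal M_{0,4}$ given by $f=z^2$ and $x_3=-x_4$. At the three boundary points we have the following data.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
boundary point & $h_1$ & $\sigma_1-\sigma_2$ & contribution\\ \hline
$12|34$ & $-1$ & $0$ & $0$\\ \hline
$13|24$ & $-2$ & $-1$ & $2$\\ \hline
$14|23$ & $-2$ & $-1$ & $2$\\ \hline
\end{tabular}
\end{center}
For $M=c_1(\cN)$ we have $M^2=9$ and $MK=3$, so $c_1(-R\pi_*\cN)$ has degree $-3$. The total in \eqref{eq:introhur} is $-3+4=1$, as it must be.

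\medskip
\paragraph{\textbf{Outlook}}
Like the formula of \cite{HMPPS}, our formulas are written on a subdivision that depends on a stability condition, and they reach $\Mbar_{g,n}$ by pushforward. It would be useful to carry out this pushforward in general and to obtain a sum over stable graphs in the style of Pixton's formula. The formulas also do not separate the spin and hyperelliptic components of a stratum. For the spin components the natural replacement of \eqref{eq:quot} is quadratic in the section, so a further idea is needed there.

\end{document}
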